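\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\grad}{\operatorname{grad}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eop}{\hfill\rule{6pt}{6pt}\medskip}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}

\begin{document}

\begin{center}
{\Large\sc Travelling times and boundary rigidity\\ of spacetimes}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent
{\sc Abstract.}

\medskip

{\footnotesize\noindent
We ask whether a compactly supported change of a spacetime can be detected from the proper times of the particles that cross it. We prove that it can, in every dimension, for Minkowski space, for anti-de Sitter and de Sitter space (on natural regions), and for products $\R\times N$ with $N$ an arbitrary complete Riemannian manifold. In particular, a globally hyperbolic compact perturbation of Minkowski space is isometric to Minkowski space if it has the same time separation function outside a compact set, or if its timelike geodesics have no conjugate points. Andersson, Dahl and Howard treated surfaces in 1996, and needed an extra hypothesis on volumes in higher dimensions. Our main tool is a formula which recovers Lorentzian volume from travelling times by analytic continuation.\par}

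\section{Introduction}\label{sec1}

Let $(N,h)$ be a complete connected $C^\infty$ Riemannian manifold of dimension $n\geq1$, let $f>0$ be a smooth function on an open interval $I\supset[-T,T]$, and set
$$M_0=I\times N,\qquad g_0=-dt^2+f(t)^2h .$$
This includes Minkowski space ($N=\R^n$, $f=1$, $I=\R$), de Sitter space ($N=\mathbb S^n$, $f=\cosh t$, $I=\R$) and the standard globally hyperbolic region of anti-de Sitter space ($N=\mathbb H^n$, $f=\cos t$, $I=(-\pi/2,\pi/2)$). Let $K_0\subset\{|t|<T\}$ be a compact domain with smooth boundary. Write $\Omega=M_0\setminus K_0$ and $S_\pm=\{\pm T\}\times N$, and let $\pi:M_0\to N$ be the projection.

A {\it modification} of $M_0$ is a connected time-oriented $C^\infty$ Lorentzian manifold $(M,g)$ obtained by replacing $K_0$ with a compact manifold $K$ having the same boundary, so that on $\overline\Omega$ we have $g=g_0$ and $\partial_t$ is future-directed. The topology of $K$ is not prescribed. We call $M$ {\it trivial} if there is an isometry $M_0\to M$ equal to the identity on $\{|t|\geq T\}$.

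The problem studied here is whether a non-trivial modification can always be detected by timing freely falling particles. This is the Lorentzian version of the boundary and lens rigidity problems of Riemannian geometry. The data are as follows.

\begin{definition}
For $y,y'\in N$, let $\TT_M(y,y')$ be the set of lengths (proper times) of the timelike geodesics of $M$ from $(-T,y)$ to $(T,y')$. These sets form the {\em travelling times spectrum} of $M$.
\end{definition}

The numbers in $\TT_M(y,y')$ carry no labels or directions. If $M$ is globally hyperbolic and the time separation $d_M(y,y')$ of the two points is positive, then it belongs to $\TT_M(y,y')$, by the Avez--Seifert theorem \cite[Ch.~14]{ON}.

We call $M$ {\it non-trapping} if $c^{-1}(K)$ is compact for every inextendible causal geodesic $c$. Strongly causal modifications, and so globally hyperbolic ones, are non-trapping \cite[Ch.~14]{ON}. A future-directed causal curve can cross $S_\pm$ only in the direction of increasing $t$. Hence in a non-trapping $M$ every inextendible causal geodesic crosses each of $S_-$ and $S_+$ exactly once, and does so transversally.

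Let $u$ be tangent to $S_-$ at $(-T,y)$, with $|u|\leq1$ in the metric $g_0$, and let $c_{y,u}$ be the geodesic with initial velocity $\partial_t+u$. Denote by $\theta(y,u)$ the value of its parameter on $S_+$, and by $\sigma(y,u)$ its velocity there, base point included. Both are smooth up to $|u|=1$. For $|u|<1$ the travelling time is
$$\tau(y,u)=\theta(y,u)\sqrt{1-|u|^2}.$$
The same objects for $M_0$ are written $\theta_0,\sigma_0,\tau_0$.

In the Riemannian case, domains in Euclidean space, in an open hemisphere and in hyperbolic space are boundary rigid \cite{Mi,Gro,BCG}, and a compact perturbation of Euclidean space without conjugate points is flat \cite{GG,C}. The proofs rely on the fact that lengths of geodesics determine the volume, by Santal\'o's formula. Noakes and Stoyanov \cite{NS} showed that even unlabelled travelling times suffice for this in scattering by generic obstacles with negligible trapping. They differentiate the separate branches of the travelling time, recover the directions of the rays, and obtain a time preserving conjugacy of the flows.

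In a spacetime the unit timelike vectors at a point form a hyperbolic space. Its volume is infinite, so Santal\'o's formula diverges. The following example suggests where the volume can be found instead.

\begin{example}\label{ex1}
{\rm Let $N$ be a flat torus of volume $1$, let $f=1$, and let $g=-dt^2+a(t)^2h$, where $a>0$ and $a=1$ outside a compact subset of $(-T,T)$. A particle of unit mass and large momentum $p$ has travelling time
$$\int_{-T}^T\Big(1+\frac{p^2}{a^2}\Big)^{-1/2}dt=\sum_{k\geq0}\binom{-1/2}{k}\,p^{-2k-1}\int_{-T}^Ta^{2k+1}\,dt .$$
The volume between $S_-$ and $S_+$ is $\int_{-T}^Ta^n\,dt$. For odd $n$ it appears in this expansion, and for even $n$ it does not. Theorem \ref{thm2} below gives one formula for both parities and for arbitrary metrics.}\eop
\end{example}

The closest earlier work is that of Andersson, Dahl and Howard \cite{ADH}. They proved that a compact perturbation of the Minkowski plane without timelike conjugate points is isometric to it, and they obtained boundary rigidity results for Lorentzian surfaces. Their results in higher dimensions require an additional assumption on volumes. Later results concern real analytic metrics \cite{LOY} or stationary metrics \cite{UYZ,St}. Oksanen, Rakesh and Salo \cite{ORS} proved rigidity of Minkowski space from measurements of waves rather than of geodesics. To our knowledge, rigidity from lengths of geodesics has remained open for general smooth perturbations, even for four-dimensional Minkowski space. One obstacle is that the linearised problem, integration over timelike lines, does not see timelike frequencies and so has no stability in Sobolev norms.

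Our main result needs no hypothesis on the volume, the curvature or the size of the modification.

\begin{theorem}\label{thm1}
Let $M$ be a non-trapping modification of $M_0$, and assume one of the following:
\begin{enumerate}
\item[{\rm(i)}] $f=1$, and $K_0$ misses some line $I\times\{y_*\}$ (this is automatic if $N$ is not compact);
\item[{\rm(ii)}] $n\geq2$, and $M_0$ is Minkowski space, or the above region of anti-de Sitter space, or de Sitter space with $K_0$ inside the static patch $\{y_1>|\tanh t|\}$.
\end{enumerate}
Then the following are equivalent:
\begin{enumerate}
\item[{\rm(A)}] $\TT_{M_0}(y,y')\subset\TT_M(y,y')$ for almost all $(y,y')\in N\times N$;
\item[{\rm(B)}] $\sigma=\sigma_0$ and $\theta=\theta_0$;
\item[{\rm(C)}] $M$ is trivial.
\end{enumerate}
\end{theorem}

In case (i) the manifold $N$ may have conjugate points and closed geodesics. In case (ii), too, $K_0$ misses a line $I\times\{y_*\}$, and two points of $M_0$ are joined by at most one timelike geodesic.

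\begin{corollary}\label{cor1}
Let $M_0$ and $M$ be as in Theorem \ref{thm1}. Then $M$ is trivial in each of the following situations.
\begin{enumerate}
\item[{\rm(a)}] $M$ is globally hyperbolic, $d_M=d_{M_0}$ on $N\times N$, and two points of $M_0$ are joined by at most one timelike geodesic.
\item[{\rm(b)}] $\sigma=\sigma_0$.
\item[{\rm(c)}] $M_0$ is Minkowski space, and no timelike geodesic of $M$ has conjugate points.
\item[{\rm(d)}] Case {\rm(ii)} holds, $n$ is odd, and for some $\epsilon>0$ the inclusion in {\rm(A)} holds for almost all pairs with $0<d_{M_0}(y,y')<\epsilon$.
\end{enumerate}
\end{corollary}

Thus in four spacetime dimensions it is enough to time particles that are arbitrarily close to the speed of light. We do not settle whether unparametrised light rays determine the conformal class, and we prove rigidity only for the backgrounds listed above.

The first step of the proof, Lemma \ref{lem1}, adapts the method of \cite[\S2]{NS}. The next step, Theorem \ref{thm2}, shows that the volumes of $K$ and $K_0$ agree, and is the main new ingredient. It uses the analytic continuation of M.~Riesz \cite{R,GS}; related regularisations occur in the renormalised volume of \cite{Gra} and the Crofton formulas of \cite{BFS}. The last step is a volume inequality which is strict unless $M$ is trivial. Comparisons of this kind are classical (see \cite{Mi,C,ADH}). We prove the one needed for products in \S\ref{sec2}, and one for null geodesics in \S\ref{sec3}. Part (c) of Corollary \ref{cor1} is proved in \S\ref{sec4}.

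\section{Proof of Theorem \ref{thm1}}\label{sec2}

The central step is the following formula, which needs neither (i) nor (ii). Here $dy$ and $du$ are the measures on $S_-$ and its tangent spaces induced by $g_0$, and
$$z_0=-\frac{n+1}{2}.$$

\begin{theorem}\label{thm2}
Let $M$ and $M'$ be non-trapping modifications of $M_0$, in which $K_0$ is replaced by $K$ and $K'$. Then $\theta-\theta'$ has compact support, the function
\begin{equation}\label{eqZ}
Z(z)=\frac1{\Gamma(z+1)}\int_{S_-}\int_{|u|<1}(1-|u|^2)^z\,(\theta-\theta')(y,u)\,du\,dy
\end{equation}
extends from ${\rm Re}\,z>-1$ to an entire function, and
$$Z(z_0)=\pi^{(n-1)/2}\,(\vol K-\vol K').$$
In particular, if $\theta=\theta'$ then $\vol K=\vol K'$.
\end{theorem}

We begin with two lemmas. The first recovers directions from unlabelled times, as in \cite{NS}. Sard's theorem takes the place of the genericity assumption made there.

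\begin{lemma}\label{lem1}
Let $M$ be non-trapping, and suppose that $\TT_{M_0}\subset\TT_M$ almost everywhere in an open set $W\subset N\times N$. Then $\sigma=\sigma_0$ and $\theta=\theta_0$ at every $(y,u)$ with $|u|<1$ for which the pair of endpoints of the geodesic in $M_0$ lies in $W$.
\end{lemma}

\noindent
{\bf Proof:} Let $D=\{(y,u):|u|<1\}$, a manifold of dimension $2n$. Let $E,E_0:D\to N\times N$ assign to $(y,u)$ the endpoints of its geodesic in $M$ and $M_0$. If a variation of $(y,u)$ moves the endpoints by vectors $a$ and $a'$, the first variation formula gives
\begin{equation}\label{eqvar}
\delta\tau=g(v,a)-g(v',a'),
\end{equation}
where $v$ and $v'$ are the unit velocities at the two ends. A future-directed unit vector at a point of $S_\pm$ is determined by its products with the vectors tangent to $S_\pm$. So wherever $E$ is a local diffeomorphism, the differential of $\tau\circ E^{-1}$ determines $v$ and $v'$.

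The regular points of $E_0$ are dense in $D$. Indeed, a unit speed geodesic of $M_0$ conserves $p=f^2|\dot y|_h$, and initially $p=f(-T)|u|/\sqrt{1-|u|^2}$. It projects to a geodesic segment of $N$ of length
$$L(p)=\int_{-T}^Tpf^{-2}\,(1+p^2f^{-2})^{-1/2}\,dt,$$
and $L'(p)>0$. Hence $E_0$ is regular at $(y,u)$, $u\neq0$, unless the ends of this segment are conjugate in $N$. For fixed $y$ and $u/|u|$ this happens only for a discrete set of values of $|u|$.

Let $E_0$ map an open set $O$ diffeomorphically onto $W_0\subset W$, and put $F_0=\tau_0\circ(E_0|_O)^{-1}$. Cover the regular points of $E$ by countably many open sets $O_j$, $j\geq1$, on which $E$ is a diffeomorphism onto some $W_j$, and put $F_j=\tau\circ(E|_{O_j})^{-1}$. By Sard's theorem and the hypothesis, almost every point of $W_0$ lies in one of the sets
$$A_j=\{w\in W_0\cap W_j: F_j(w)=F_0(w)\}.$$
The part of $A_j$ where $dF_j\neq dF_0$ is a hypersurface and has measure zero. So for almost every $w\in W_0$ there is a geodesic of $M$ with the same endpoints, length and end velocities as the geodesic of $M_0$ with initial data $(E_0|_O)^{-1}(w)$. Thus $(\sigma,\theta)=(\sigma_0,\theta_0)$ on a dense subset of $O$. Such sets $O$ cover a dense subset of $E_0^{-1}(W)$, and the lemma follows by continuity. \eop

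The second lemma is standard \cite{GS}. Its proof is recalled in the Appendix.

\begin{lemma}\label{lem2}
Let $a(\rho,z)$ be smooth on $[0,1]\times\mathbb C$ and holomorphic in $z$. Then
$$\mathcal J[a](z)=\frac1{\Gamma(z+1)}\int_0^1(1-\rho^2)^z\rho^{n-1}a(\rho,z)\,d\rho$$
extends to an entire function, whose value at any point $z$ depends only on $a(\cdot,z)$. Moreover $\mathcal J[1](z)=\Gamma(n/2)/\big(2\Gamma(z+1+n/2)\big)$.
\end{lemma}

\noindent
{\bf Proof of Theorem \ref{thm2}:} Let $\Sigma=M\setminus\{|t|>T\}$, and let $C$ be the set of future-directed causal vectors based in $\Sigma$. For $v\in C$, follow the geodesic with velocity $v$ back to $S_-$. Let $(-T,y(v))$ be the point reached, and let $e(v)>0$ be the value of $dt$ on the velocity there. By transversality, $y$ and $e$ are smooth on $C$, including at null vectors. Both are invariant under the geodesic flow, and $y(rv)=y(v)$, $e(rv)=re(v)$ for $r>0$.

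A causal curve in $\Sigma\cap\overline\Omega$ projects to a curve in $N$ of length at most $\Lambda=\int_{-T}^Tdt/f$. Choose $\beta\in C_0^\infty(N)$ equal to $1$ on the closed $\Lambda$-neighbourhood of $\pi(K_0)$, and put $b(v)=\beta(y(v))$. Define $b'$ in the same way for $M'$. We note three properties.

First, $b=1$ along every geodesic that meets $K$, because such a geodesic runs in $\Omega$ from $S_-$ until it first meets $\partial K$. In particular $\theta=\theta'$ wherever $\beta\neq1$.

Second, $b$ vanishes outside a compact part of $\Sigma$. Indeed, a geodesic with $b\neq0$ reaches a point $x\in\Sigma\cap\Omega$ through $\Omega$, either from $S_-$ or from $\partial K$. In both cases $\pi(x)$ is within distance $\Lambda$ of the support of $\beta$.

Third, $b=b'$ over $\Sigma\cap\Omega$. Traced backwards from a point of this set, the geodesics of $M$ and $M'$ coincide until they reach $S_-$ or $\partial K_0$, and in the latter case $b=b'=1$.

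The geodesic flow preserves the Liouville measure $d\vol_g\,dv$, where $dv$ is Lebesgue measure in an orthonormal frame. For real $z>0$ we integrate the invariant function
$$b(v)\,|g(v,v)|^z\,{\bf 1}_{\{e(v)\leq1\}}$$
over $C$ in two ways.

We first integrate along orbits. Each orbit starts on $S_-$ at a unique vector $v=r(\partial_t+u)$ and stays over $\Sigma$ for the time $\theta(y,u)/r$. On $S_-$ we have $e=r$ and $dv=r^n\,dr\,du$, and the flux of the Liouville measure is $r\,dy\,dv$. So the integral equals
$$\frac1{2z+n+1}\int_{S_-}\int_{|u|<1}\beta(y)\,(1-|u|^2)^z\,\theta(y,u)\,du\,dy .$$

Next we integrate over the fibres. Choose a smooth future-directed unit timelike vector field $X$ on $M$ equal to $\partial_t$ on $\Omega$, and write $v=r(X+u)$ with $u\perp X$ and $|u|\leq1$. Now $r$ ranges over $0<r\leq1/e(X+u)$, and the integral equals
$$\frac1{2z+n+1}\int_\Sigma\int_{|u|<1}(1-|u|^2)^z\,b(X+u)\,e(X+u)^{-(2z+n+1)}\,du\,d\vol_g .$$
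Set
$$a(\rho,z)=\int_\Sigma\int_{|\omega|=1}b(X+\rho\omega)\,e(X+\rho\omega)^{-(2z+n+1)}\,d\omega\,d\vol_g ,$$
and define $a'$ likewise for $M'$. By the second property these functions satisfy the hypotheses of Lemma \ref{lem2}. Comparing the two expressions for $M$ and for $M'$, and using the first property, we get $Z(z)=\mathcal J[a-a'](z)$ for $z>0$. This gives the entire extension.

At $z=z_0$ the exponent of $e$ vanishes. Then the contributions of $\Sigma\cap\Omega$ to $a$ and $a'$ cancel by the third property, while $b=1$ over $K$ and $b'=1$ over $K'$. Therefore, for all $\rho$,
$$a(\rho,z_0)-a'(\rho,z_0)=\frac{2\pi^{n/2}}{\Gamma(n/2)}\,(\vol K-\vol K').$$
Since $z_0+1+n/2=1/2$, Lemma \ref{lem2} gives $Z(z_0)=\pi^{n/2}(\vol K-\vol K')/\Gamma(1/2)$. \eop

The next two lemmas are used here and again in \S\ref{sec3}.

\begin{lemma}\label{lem3}
Consider a Euclidean vector bundle of rank $m$ over a connected manifold $P$. For $0\leq s\leq1$ and $y\in P$, let $\gamma(s,y)$ be a positive semidefinite symmetric endomorphism of the fibre at $y$, smooth in $(s,y)$ and invertible for $s=0,1$. Let $Y$ be the set of $y$ for which $\gamma(s,y)$ is invertible for all $s$. Suppose that $Y\neq\emptyset$ and that
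$$\int_0^1\tr\gamma(s,y)^{-1}\,ds=m\qquad\mbox{for all }y\in Y .$$
Then $Y=P$, and for every $y$
$$\int_0^1\Big(\sqrt{\det\gamma(s,y)}-1\Big)ds\geq0,$$
with equality only if $\gamma(s,y)$ is the identity for all $s$.
\end{lemma}

\noindent
{\bf Proof:} The set $Y$ is open. Let $\lambda(s,y)$ be the least eigenvalue of $\gamma(s,y)$. If $y\in\overline Y$, Fatou's lemma gives $\int_0^1ds/\lambda(s,y)\leq m$. Suppose that $\gamma(s_0,y)\xi=0$ for a unit vector $\xi$. Then $0<s_0<1$, and the smooth non-negative function $\la\gamma(s,y)\xi,\xi\ra$ vanishes at $s_0$. So $\lambda(s,y)=O((s-s_0)^2)$ and the integral diverges, a contradiction. Hence $Y$ is closed, and $Y=P$.

The inequalities $x-1\geq\log x\geq1-1/x$ give
$$\sqrt{\det\gamma}-1\ \geq\ \tfrac12\log\det\gamma\ \geq\ \tfrac12\,(m-\tr\gamma^{-1}),$$
and the second of these is strict unless $\gamma$ is the identity. It remains to integrate in $s$. \eop

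\begin{lemma}\label{lem4}
Let $\Psi:M_0\to M$ be a local diffeomorphism equal to the identity outside a compact set. Then $\Psi$ is a diffeomorphism, and
$$\vol K-\vol K_0=\int_{M_0}(\Psi^*d\vol_g-d\vol_{g_0}).$$
\end{lemma}

\noindent
{\bf Proof:} Let $\Psi$ be the identity outside the compact set $L\supset K_0$. Then $\Psi$ is proper, so it is a covering of $M$. A point of $\Omega$ outside $L\cup\Psi(L)$ has only one preimage. Thus $\Psi$ is a diffeomorphism, and it maps $L$ onto $K\cup(L\setminus K_0)$. \eop

\noindent
{\bf Proof of Theorem \ref{thm1}:} Clearly (C) implies (A). By Lemma \ref{lem1} and continuity up to $|u|=1$, (A) implies (B). Assume (B). Theorem \ref{thm2}, applied with $M'=M_0$, gives $\vol K=\vol K_0$. In case (ii), (C) now follows from the first part of Theorem \ref{thm3} in \S\ref{sec3}, whose proof does not use the present theorem. We turn to case (i).

Define $\Psi:M_0\to M$ by $\Psi(t,y)=c_{y,0}(t+T)$. By (B), $\Psi$ is the identity near $S_\pm$ and on $\{|t|\geq T\}$. It is also the identity on every line $I\times\{y\}$ that misses $K_0$. The curves $\Psi(\cdot,y)$ are unit speed geodesics normal to $S_-$, so by the Gauss lemma
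$$G:=\Psi^*g=-dt^2+\gamma_t ,$$
where $\gamma_t$ is a smooth symmetric form on $N$. It is positive semidefinite, and it is definite exactly where $d\Psi$ is invertible.

Let $Y$ be the open set of $y$ such that $\gamma_t(y)$ is definite for all $t$. It contains $y_*$. On $I\times Y$ the form $G$ is a Lorentzian metric and $\Psi$ is a local isometry into $M$. Fix $y\in Y$, local coordinates near $y$, and a covector $\eta$ at $y$. The geodesics of $G$ are governed by the Hamiltonian $\frac12(-\zeta_t^2+\gamma^{ij}\zeta_i\zeta_j)$. Take the one starting at $(-T,y)$ with $\zeta_t=-1$ and $\zeta_i=\epsilon\eta_i$. Its momenta change by $O(\epsilon^2)$, so it reaches $S_+$ at the point with coordinates
$$y^i+\epsilon\int_{-T}^T\gamma_t^{ij}(y)\,\eta_j\,dt+O(\epsilon^2).$$
Its image under $\Psi$ is a geodesic of $M$ with the same initial velocity and the same endpoint. By (B), this is also the endpoint of the corresponding geodesic of $M_0$. Comparing terms of order $\epsilon$ gives
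$$\int_{-T}^T\gamma_t^{ij}(y)\,dt=2T\,h^{ij}(y),\qquad y\in Y .$$

So Lemma \ref{lem3} applies to $h^{-1}\gamma_t$, after rescaling $t$. It shows that $Y=N$, so $\Psi$ is a local diffeomorphism. By Lemma \ref{lem4}, $\Psi$ is a diffeomorphism and
$$0=\vol K-\vol K_0=\int_N\int_{-T}^T\Big(\sqrt{\det(h^{-1}\gamma_t)}-1\Big)dt\,d\vol_h .$$
By Lemma \ref{lem3} the inner integral is non-negative. It is continuous in $y$, so it vanishes identically, and therefore $\gamma_t=h$. Thus $\Psi$ is the required isometry. \eop

\noindent
{\bf Proof of Corollary \ref{cor1}(a), (b):} In (a), the set $\TT_{M_0}(y,y')$ is either empty or consists of $d_{M_0}(y,y')>0$. This number equals $d_M(y,y')$, which lies in $\TT_M(y,y')$. So (A) holds.

In (b), formula \eqref{eqvar} shows that $d\tau=d\tau_0$ on the connected manifold $\{|u|<1\}$. Also $\tau=\tau_0$ at $(y_*,0)$. So (B) holds. \eop

\section{Null Geodesics}\label{sec3}

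Throughout this section $M_0$ and $K_0$ are as in case (ii) of Theorem \ref{thm1}. Here the volume inequality comes from null geodesics alone.

\begin{theorem}\label{thm3}
Let $M$ be non-trapping, and suppose that $\sigma=\sigma_0$ and $\theta=\theta_0$ for $|u|=1$. Then $\vol K\geq\vol K_0$, and equality holds only if $M$ is trivial.

If, in addition, $n$ is odd and
\begin{equation}\label{eqjet}
(\theta-\theta_0)(y,\rho\omega)=o\big((1-\rho)^{(n-1)/2}\big)\quad\mbox{as }\rho\to1
\end{equation}
for all $y$ and all unit vectors $\omega$, then $M$ is trivial.
\end{theorem}

We replace the lines $I\times\{y\}$ of \S\ref{sec2} by the following families.

\begin{definition}
A {\em null beam} is a future-directed null vector field $V$ on an open set $U$, with $K_0\subset U\subset M_0$, such that:
\begin{itemize}
\item locally $V=\grad w$ for a function $w$ whose level sets are totally geodesic;
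\item the integral curves of $V$, called {\em generators}, are inextendible in $M_0$;
\item $P=U\cap S_-$ is connected and not compact.
\end{itemize}
\end{definition}

Since $V$ is a null gradient, the generators are affinely parametrised geodesics.

\begin{lemma}\label{lem5}
Every null geodesic of $M_0$ that meets $K_0$ is, up to parametrisation, a generator of a null beam.
\end{lemma}

\noindent
{\bf Proof:} In Minkowski space take a constant field $V$.

The other two spaces lie in quadrics $Q=\{\la x,x\ra=\pm1\}$. The geodesics of $Q$ are its sections by planes through the origin. In particular its null geodesics are the lines $x+sk$ with $\la k,k\ra=\la x,k\ra=0$, and its sections by linear hyperplanes are totally geodesic. Let $k(w)$ be a curve of non-zero null vectors, and suppose that a smooth function $w(x)$ satisfies
\begin{equation}\label{eqw}
\la x,k(w)\ra=0,\qquad\la x,k'(w)\ra\neq0 .
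\end{equation}
Then the level sets of $w$ are totally geodesic, and $\grad w=-k(w)/\la x,k'(w)\ra$ is null. Both expressions in \eqref{eqw} are constant along the line $x+sk(w)$, because $\la k,k\ra=\la k,k'\ra=0$. We take $V=\pm\grad w$, with the future-directed sign.

For anti-de Sitter space write $x=(\sin t,\,y\cos t)\in\R^{2,n}$, where $y\in\mathbb H^n\subset\R^{1,n}$. Since $t$ is strictly monotone along the given geodesic, its direction is $(1,\kappa)$ for a unit spacelike vector $\kappa\in\R^{1,n}$. As $n\geq2$, there is a non-zero null vector $\ell\in\R^{1,n}$ orthogonal to $\kappa$. Put $k(w)=(1,\kappa+w\ell)$. Then $\la x,k'(w)\ra=\la y,\ell\ra\cos t$ never vanishes. So \eqref{eqw} defines $w$ on $U=M_0$, and the given geodesic is a generator with $w=0$.

For de Sitter space write $x=(\sinh t,\,y\cosh t)\in\R^{1,n+1}$, where $y\in\mathbb S^n$. Then $K_0\subset\{x_1>|x_0|\}$. Put $k(w)=(1,\cos w,\sin w,0,\dots,0)$. After a rotation fixing the $x_0$ and $x_1$ axes, the given geodesic has direction $k(w_*)$ for some $w_*$. The set
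$$U=\{x_1^2+x_2^2>x_0^2\}=\{x_3^2+\dots+x_{n+1}^2<1\}$$
contains $K_0$ and is invariant under moving along the lines of direction $k(w)$ in $Q$. On $U$, \eqref{eqw} has exactly two solutions $w\in\R/2\pi\mathbb Z$, distinguished by the sign of $\la x,k'(w)\ra$. Choose the one which equals $w_*$ on the given geodesic. Finally, $P=\{y_1^2+y_2^2>\tanh^2T\}$ is the product of a circle and an open ball of dimension $n-1\geq1$. \eop

\noindent
{\bf Proof of Theorem \ref{thm3}:} Fix a null beam. Use as coordinates on $U$ the point $y\in P$ where a generator meets $S_-$ and the flow time $s$ of $V$ from that point. The generator meets $S_+$ at a time $s_+(y)$, which is smooth in $y$.

Let $\Psi(s,y)$ be the point with parameter $s$ on the geodesic of $M$ whose initial velocity is $V(y)$. By hypothesis, $\Psi$ is the identity near $S_\pm$ and for $|t|\geq T$. It is also the identity on generators that miss $K_0$. The generators that meet $K_0$ form a compact, hence proper, subset of $P$. So $\Psi$ is the identity outside a compact subset of $U$, and we extend it by the identity to $M_0$. Put $G=\Psi^*g$.

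The restriction of $w$ to $P$ has no critical points, since $P$ is spacelike. Choose local coordinates $(w,y^1,\dots,y^{n-1})$ on $P$. The curves $\Psi(\cdot,y)$ are null geodesics, so the components $G(\partial_s,\cdot)$ do not depend on $s$. Hence
$$G_{ss}=0,\qquad G_{si}=0,\qquad G_{sw}=1,$$
and the same holds for $g_0$. Let $\gamma=(G_{ij})$ and $\gamma^0=((g_0)_{ij})$, where $1\leq i,j\leq n-1$. These are forms on the bundle $\ker dw\subset TP$. The form $\gamma$ is positive semidefinite, because the vectors $\partial_i\Psi$ are orthogonal to a null vector. Also $\det G=-\det\gamma$, so $d\Psi$ is invertible exactly where $\gamma$ is definite. The form $\gamma^0$ is definite, and it is independent of $s$ because the level sets of $w$ are totally geodesic:
$$\partial_s\gamma^0_{ij}=-2g_0(V,\nabla_{\partial_i}\partial_j)=0 .$$

Suppose that $\gamma$ is definite along the whole generator through $y$. Near this generator $G$ is a Lorentzian metric, with $G^{sw}=1$, $G^{ww}=G^{wi}=0$ and $G^{ij}=\gamma^{ij}$. Its geodesics have the Hamiltonian
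$$\zeta_s\zeta_w+\tfrac12G^{ss}\zeta_s^2+G^{si}\zeta_s\zeta_i+\tfrac12\gamma^{ij}\zeta_i\zeta_j .$$
Take the null geodesic starting at $y$ with $\zeta_w=1$, $\zeta_i=\epsilon\eta_i$ and $\zeta_s=O(\epsilon^2)$, the last being fixed by the null condition. The derivatives of the Hamiltonian in the position variables are quadratic in $(\zeta_s,\zeta_i)$, so all momenta change by $O(\epsilon^2)$. Therefore, on reaching $S_+$, the coordinate $y^i$ has changed by
$$\epsilon\int_0^{s_+(y)}\gamma^{ij}(s,y)\,\eta_j\,ds+O(\epsilon^2).$$
The same formula holds for $g_0$, with $\gamma^0$ in place of $\gamma$. The two endpoints agree by hypothesis, so
$$\int_0^{s_+(y)}\gamma(s,y)^{-1}\,ds=s_+(y)\,\gamma^0(y)^{-1}.$$

We can now apply Lemma \ref{lem3} to $(\gamma^0)^{-1}\gamma$, with the parameter $s/s_+(y)$. It shows that $\Psi$ is a local diffeomorphism, and hence a diffeomorphism by Lemma \ref{lem4}. On $U$ we have $d\vol_{g_0}=ds\,d\mu(y)$ for a smooth positive density $\mu$ on $P$. Thus
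$$\vol K-\vol K_0=\int_P\int_0^{s_+(y)}\Big(\sqrt{\det\big((\gamma^0)^{-1}\gamma\big)}-1\Big)ds\,d\mu(y)\ \geq\ 0,$$
with equality only if $\gamma=\gamma^0$.

Assume from now on that $\vol K=\vol K_0$. Then $\gamma$ is independent of $s$ for every null beam. Along $c=\Psi(\cdot,y)$ consider the Jacobi fields $J_i=\partial_i\Psi$, which together with $\dot c$ span $\dot c^{\perp}$. The matrix
$$g(J_i',J_j)=-g(\dot c,\nabla_{\partial_i}\partial_j\Psi)$$
is symmetric, so it equals $\frac12\partial_s\gamma_{ij}=0$. Also $g(J_i',\dot c)=0$. Hence $J_i'$ is a multiple of $\dot c$, and so is $J_i''$. The Jacobi equation now gives
\begin{equation}\label{eqnull}
g(R(\xi,\dot c)\dot c,\xi)=0\qquad\mbox{for all }\xi\perp\dot c .
\end{equation}
If a null geodesic of $M$ meets $K$, then the geodesic of $M_0$ with the same velocity on $S_-$ meets $K_0$. By Lemma \ref{lem5}, \eqref{eqnull} therefore holds for all null vectors based in $K$. It also holds over $\Omega$. A connected Lorentzian manifold of dimension at least three which satisfies \eqref{eqnull} for all null vectors has constant curvature (\cite{H}, \cite[Ch.~8]{ON}). So $M$ has the same constant curvature as $M_0$.

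Since $M$ is diffeomorphic to $M_0$, it is simply connected. It therefore has a developing map $\Phi:M\to Q$, a local isometry into the model space $Q\supset M_0$ (the quadric, or Minkowski space). We normalise $\Phi$ to be the identity on $\{t<-T\}$. Then $\Phi$ is the identity on the component of $\Omega$ containing this set. That component contains every line $I\times\{y\}$ missing $K_0$, and hence also $\{t\geq T\}$, so its complement in $M$ is compact. Attach $Q\setminus M_0$ to $M$ and extend $\Phi$ by the identity. The covering argument of Lemma \ref{lem4} shows that the extended map is a diffeomorphism onto $Q$. Thus $\Phi$ is an isometry of $M$ onto $M_0$, and $M$ is trivial.

Finally, let $n$ be odd and assume \eqref{eqjet}. The function $\theta-\theta_0$ is smooth and compactly supported, so by Taylor's formula it is $O\big((1-|u|^2)^{(n+1)/2}\big)$ uniformly. The integral in \eqref{eqZ} is then holomorphic for ${\rm Re}\,z>z_0-1$. On the other hand, $1/\Gamma(z+1)$ vanishes at $z_0$, because $z_0+1=(1-n)/2$ is a non-positive integer. So $Z(z_0)=0$. By Theorem \ref{thm2} the volumes agree, and $M$ is trivial. \eop

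\noindent
{\bf Proof of Corollary \ref{cor1}(d):} The set $W=\{0<d_{M_0}<\epsilon\}$ is open. It contains the endpoints of all geodesics of $M_0$ with $1-\delta<|u|<1$, for some $\delta>0$. By Lemma \ref{lem1} and continuity, $\sigma=\sigma_0$ and $\theta=\theta_0$ for $1-\delta<|u|\leq1$. Now apply Theorem \ref{thm3}. \eop

\section{No Conjugate Points}\label{sec4}

In this section $M_0$ is Minkowski space, with scalar product $\la\cdot,\cdot\ra$, and $M$ is a non-trapping modification whose timelike geodesics have no conjugate points. These geodesics are complete, since they begin and end as straight lines. For a future-directed unit timelike vector $p$ put $t_p(x)=-\la p,x\ra$.

\begin{lemma}\label{lem6}
There is a smooth function $H_p$ on $M$ such that $V_p=-\grad H_p$ is a future-directed unit timelike field, whose integral curves are the geodesics having velocity $p$ in the distant past. If $K_0\subset\{|t_p|<T'\}$, then $H_p=t_p$ on $\{|t_p|>T'\}$.
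\end{lemma}

\noindent
{\bf Proof:} After a Lorentz transformation we may assume that $p=\partial_t$ and $T'=T$. Let $s\mapsto\Psi(s,y)$ be the geodesic equal to $(s,y)$ for $s\leq-T$. In a parallel orthonormal frame normal to this geodesic, the matrix $J=\partial_y\Psi$ solves $J''+\mathcal RJ=0$ and is the identity for $s\leq-T$. Here $\mathcal R(s)$ is symmetric and compactly supported, say with $\|\mathcal R\|\leq k^2$.

We first show that $J$ is invertible, by the Riccati argument of Hopf and Green \cite{Gre}. For $r>T$, let $J_r$ be the solution equal to $(s+r)/(r-T)$ times the identity for $s\leq-T$. As there are no conjugate points, $J_r$ is invertible for $s>-r$. The matrix $A_r=J_r'J_r^{-1}$ is symmetric and satisfies $A_r'+A_r^2+\mathcal R=0$. For a unit vector $\xi$, the function $\varphi=\la A_r\xi,\xi\ra$ therefore satisfies $\varphi'\leq k^2-\varphi^2$. It stays finite for all $s>-r$, which forces $\varphi\geq-k$. Hence
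$$\det J_r(s)\geq e^{-nk(s+T)}\qquad\mbox{for }s\geq-T .$$
Letting $r\to\infty$ shows that $J$ is invertible. After the geodesic has crossed $S_+$ we have $\mathcal R=0$, and the same argument with $k=0$ gives $A=J'J^{-1}\geq0$ there.

So $\Psi$ is a local diffeomorphism. It is the identity for $s\leq-T$ and for $y\notin\pi(K_0)$. For $y\in\pi(K_0)$ the geodesic crosses $S_+$ at a uniformly bounded value of $s$, and afterwards $t$ grows at least at unit rate. Thus $\Psi$ is proper, and so it is a covering. Points with $t<-T$ have one preimage, so $\Psi$ is a diffeomorphism.

Define $H_p$ by $H_p(\Psi(s,y))=s$. By the Gauss lemma, $-\grad H_p=\partial_s\Psi$. The Hessian of $H_p$ has $V_p$ in its kernel and equals $-A$ on $V_p^\perp$. Hence, for each $t>T$, the function $H_p(t,\cdot)$ is concave on $\R^n$. It equals $t$ outside the compact set $\pi(K_0)$, so it equals $t$ everywhere. \eop

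\noindent
{\bf Proof of Corollary \ref{cor1}(c):} Let $c$ be a future-directed unit speed timelike geodesic of $M$, with velocity $p$ in the distant past. By Lemma \ref{lem6} its velocity in the distant future is also $p$. Choose $T'$ with $K_0\subset\{|t_p|<T'\}$, and points $x_1=c(s_1)$, $x_2=c(s_2)$ with $t_p(x_1)<-T'$ and $t_p(x_2)>T'$. These conditions persist when $p$ is replaced by a nearby unit timelike vector $q$.

By the reverse Cauchy--Schwarz inequality, $dH_q(\dot c)=-g(V_q,\dot c)\geq1$, with equality when $q=p$. So for $q$ near $p$
$$-\la q,x_2-x_1\ra=H_q(x_2)-H_q(x_1)\geq s_2-s_1,$$
again with equality when $q=p$. Thus $p$ is a critical point of $q\mapsto\la q,x_2-x_1\ra$ on the unit hyperboloid. It follows that $x_2-x_1=(s_2-s_1)p$. Therefore $c$ agrees with a single parametrised straight line in the distant past and in the distant future. This gives (B), and $M$ is trivial by Theorem \ref{thm1}. \eop

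\section{Appendix}

\noindent
{\bf Proof of Lemma \ref{lem2}:} Split $a$ by a cut-off function of $\rho$ into a part vanishing near $\rho=1$ and a part vanishing near $\rho=0$. For the first part the integral converges for all $z$, and both assertions are clear.

For the second part, the substitution $x=1-\rho^2$ turns the integral into $\int_0^1x^z\phi(x,z)\,dx$. Here $\phi$ is smooth, holomorphic in $z$ and zero near $x=1$, and $\phi(\cdot,z)$ is determined by $a(\cdot,z)$. For ${\rm Re}\,z>-1$, integrating by parts $j$ times gives
$$\frac1{\Gamma(z+1)}\int_0^1x^z\phi(x,z)\,dx=\frac{(-1)^j}{\Gamma(z+j+1)}\int_0^1x^{z+j}\,\partial_x^j\phi(x,z)\,dx .$$
The right-hand side is holomorphic for ${\rm Re}\,z>-j-1$, and its value at $z$ involves only $\phi(\cdot,z)$. Since $j$ is arbitrary, both assertions follow. The formula for $\mathcal J[1]$ is Euler's beta integral. \eop

\end{document}
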